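\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title[3-d extremal horizons with one Killing field]{Three dimensional vacuum extremal horizons with only one Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct vacuum extremal horizons on the three sphere and on lens spaces whose isometry groups are one dimensional. These are closed non-gradient $2$-quasi Einstein manifolds with $\lambda=0$. They show that the second rotational symmetry, which is assumed in the classification of five dimensional vacuum near-horizon geometries, does not follow from the Einstein equation.

The proof rests on a Codazzi tensor on the orbit space of the Killing field. This tensor reduces the horizon equation to a determined elliptic system, and it also prevents the solutions of that system from collapsing. Existence then follows from a degree argument.
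\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $(M,g)$ with a vector field $X$ is $m$-quasi Einstein if $Rc+\frac12\mathcal L_Xg-\frac1m X^\flat\otimes X^\flat=\lambda g$ for a constant $\lambda$. We are concerned with the case $m=2$, $\lambda=0$:
\begin{equation}\label{hor}
Rc+\tfrac12\mathcal L_Xg-\tfrac12X^\flat\otimes X^\flat=0.
\end{equation}
This is the equation which the vacuum Einstein equation imposes on a cross-section of a degenerate Killing horizon. A closed manifold $(M,g,X)$ satisfying (\ref{hor}) is called a {\em vacuum extremal horizon}, or a {\em horizon} for short. Each horizon defines a Ricci flat Lorentzian metric on $\mathbb R^2\times M$, its {\em near-horizon geometry}
\begin{equation}\label{nhg}
2\,du\Big(d\varrho+\varrho X^\flat+\tfrac14\varrho^2\big(|X|^2-\dv X\big)du\Big)+g;
\end{equation}
see \cite[Section 2]{KL3}. If $X$ is a gradient, then $X=0$ and $g$ is Ricci flat \cite{CRT}.

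Dunajski and Lucietti \cite{DL} proved that every other horizon carries a Killing field. In dimension two this completed the classification: the only nontrivial horizon on $\mathbb S^2$ is that of the extremal Kerr black hole. In dimension three, which corresponds to five dimensional spacetimes, Kunduri and Lucietti \cite{KL1} classified the horizons having {\em two} commuting Killing fields; see also \cite{HI}. If $\pi_1(M)$ is infinite, the universal cover splits off a line by a theorem of Khuri, Woolgar and Wylie \cite{KWW}, so that an additional symmetry is present.

The remaining question is whether a three dimensional horizon with finite fundamental group must have a second Killing field. It is the near-horizon form of Reall's conjecture \cite{Re} that there are five dimensional black holes with only one rotational symmetry. Horizons with a single rotational symmetry were found in spacetime dimension eight and higher in \cite{KL2}, using K\"ahler--Einstein manifolds without continuous symmetries. To our knowledge no example has been known in spacetime dimension five.

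In this paper we show that the second Killing field need not exist.

\begin{thm}\label{main1}
Let $p$ be an integer with $2\le p\le 10$. There is a smooth solution $(g,X)$ of {\rm (\ref{hor})} on $\mathbb S^3\subset\mathbb C^2$ whose Killing fields are exactly the constant multiples of the generator of the circle action
\begin{equation}\label{action}
e^{i\theta}\cdot(z_1,z_2)=(e^{i\theta}z_1,\,e^{ip\theta}z_2).
\end{equation}
Metrics obtained for different values of $p$ are not homothetic.
\end{thm}

For the associated spacetimes we obtain the following.

\begin{thm}\label{main2}
Let $2\le p\le10$ and let $n\ge1$ be prime to $p$. There is a five dimensional Ricci flat near-horizon geometry whose cross-section is the lens space $L(n,p)$ and has a one dimensional isometry group. In particular this cross-section is not isometric to any of those classified in \cite{KL1,HI}.
\end{thm}

Our solutions are not explicit. We do not address whether they occur as horizons of asymptotically flat black holes.

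Our method uses a Codazzi tensor, as does that of Kim and Shin \cite{KS}. For a three dimensional {\em gradient} $m$-quasi Einstein manifold, they multiplied a curvature expression by a power of the potential function to obtain a Codazzi tensor, and used that tensor to control the overdetermined equation. Their tensor relies on $X$ being a gradient. We work on the two dimensional orbit space $\Sigma$ of the Killing field. There the trace-free part of (\ref{hor}), suitably weighted, is a Codazzi tensor $\cC$ whenever a determined elliptic system holds. Hopf's argument shows that $\cC$ vanishes, so it is enough to solve this system. The fact that weighted constraints satisfy the Cauchy--Riemann equations was used by Wiseman \cite{Wi} in his numerical construction of static black strings.

The elliptic system has a symmetry which inverts the length of the Killing field. This is the electric-magnetic duality of Kaluza--Klein theory; see \cite{GW}. We look for solutions on which a half-turn of $\Sigma$ acts as this duality. In this class there is just one solution with a second Killing field, and it is unstable when $2\le p\le 10$. A degree argument of the kind used for positive solutions of semilinear equations \cite{FLN} then gives another solution. The main work is the a priori estimate, in which the equation $\cC=0$ is used to exclude long thin necks.

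The sections are arranged as follows. In Section 2 we reduce (\ref{hor}) to the orbit space and find the Codazzi tensor. In Section 3 we set up a family of elliptic systems on the orbit space of (\ref{action}). Section 4 treats the case when the Killing field has constant length. Section 5 gives a priori estimates in the general case. In Section 6 we construct the horizons and prove both theorems.

\section{Three dimensional horizons and a Codazzi tensor}

We write $S^\circ$ for the trace-free part of a symmetric $2$-tensor $S$ on a surface, and $df^2$ for $df\otimes df$.

Let $\xi$ be a Killing field of $(M,g)$ and let $w>0$ be a function with $\xi w=0$. As in \cite{DL}, we take $X$ of the form
\begin{equation}\label{Xdef}
X=w^{-2}\big(\xi-\nabla w^2\big).
\end{equation}
The terms containing both $\xi$ and $dw$ cancel in $\mathcal L_Xg-X^\flat\otimes X^\flat$, and (\ref{hor}) becomes
\begin{equation}\label{horw}
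Rc-\frac2w\nabla dw=\frac1{2w^4}\,\xi^\flat\otimes\xi^\flat .
\end{equation}

Let $(\Sigma,h)$ be an oriented Riemannian $2$-orbifold with Gauss curvature $K$, and let $y,v$ be functions on $\Sigma$. We put
\begin{gather*}
P_1=\Delta y+|\nabla y|^2,\qquad P_2=\Delta v+\langle\nabla y,\nabla v\rangle,\qquad
P_3=K-\tfrac14|\nabla y|^2-\tfrac34|\nabla v|^2,\\
\cC=e^y\big(\nabla dy+\tfrac32dy^2+\tfrac32dv^2\big)^\circ .
\end{gather*}

\begin{lemma}\label{reduce}
Let $M\to\Sigma$ be the quotient map of a circle action without fixed points on a $3$-manifold, and let $\xi$ be a nonzero constant multiple of its generator. Let $\vartheta$ be an invariant $1$-form with $\vartheta(\xi)=1$ and $d\vartheta=e^{-2y-3v}dA_h$. Set
\begin{equation}\label{gdef}
g=e^{-y-v}h+e^{2v}\vartheta^2,\qquad w=e^{(y-v)/2}.
\end{equation}
Then {\rm (\ref{horw})} holds if and only if
\begin{equation}\label{red}
P_2=-e^{-3y}\sinh3v,\qquad P_3=\tfrac12e^{-3y}\cosh3v,\qquad \cC=0 .
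\end{equation}
\end{lemma}

\begin{proof}
In this proof the operators on $\Sigma$ refer to $g_\Sigma=e^{-y-v}h$ unless they are marked with $h$. Put $\varphi=|\xi|=e^v$ and $E=\xi/\varphi$, and write $d\vartheta=k\,dA$. Then $w^2\varphi=e^y$ and $w^2\varphi^3k=1$. Put
$$j=\tfrac12\varphi^2k^2=\tfrac12e^{-2y-2v},\qquad f=\tfrac12\varphi^2w^{-4}=\tfrac12e^{-2y+4v}.$$
The right hand side of (\ref{horw}) is $fE^\flat\otimes E^\flat$. Denote the left hand side by $S$. The curvature formulas for a circle bundle give
\begin{align*}
S(E,E)&=j-\Delta v-\langle\nabla y,\nabla v\rangle,\\
S(E,\cdot)|_{E^\perp}&=\pm\tfrac12w^{-2}\varphi^{-2}*d(w^2\varphi^3k)=0,\\
S|_{E^\perp}&=(K_{g_\Sigma}-j)g_\Sigma-\varphi^{-1}\nabla d\varphi-2w^{-1}\nabla dw\\
&=(K_{g_\Sigma}-j)g_\Sigma-\nabla dy-\tfrac12(dy-dv)^2-dv^2 .
\end{align*}
After division by $e^{y+v}$, the equation $S(E,E)=f$ is the first equation in (\ref{red}).

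We have $(\nabla dy)^\circ=\big(\nabla^hdy+dy^2+\frac12(dy\otimes dv+dv\otimes dy)\big)^\circ$. So the trace-free part of $S|_{E^\perp}$ is $-e^{-y}\cC$.

Finally, $e^{y+v}K_h=K_{g_\Sigma}-\frac12\Delta(y+v)$. Hence the trace of $S|_{E^\perp}$ vanishes if and only if
$$e^{y+v}K_h=j-\tfrac12\Delta v+\tfrac14|\nabla y-\nabla v|^2+\tfrac12|\nabla v|^2 .$$
When $\Delta v=j-f-\langle\nabla y,\nabla v\rangle$, the right hand side equals $\frac12(j+f)+\frac14|\nabla y|^2+\frac34|\nabla v|^2$. This gives the second equation in (\ref{red}).
\end{proof}

The system (\ref{red}) is overdetermined. The next lemma allows us to replace $\cC=0$ by a single scalar equation. Recall that on a surface a trace-free symmetric tensor is a Codazzi tensor if and only if it is divergence free, and that it is then the real part of a holomorphic quadratic differential.

\begin{lemma}\label{codazzi}
For arbitrary $h$, $y$ and $v$,
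\begin{equation}\label{divC}
\dv\cC=e^y\big\{\tfrac12dP_1+(P_1+P_3)\,dy+\tfrac32P_2\,dv\big\}.
\end{equation}
In particular, suppose that for a function $\Phi=\Phi(v)$ and a function $\nu$ on $\Sigma$,
$$P_1=e^{-3y}\Phi-\nu e^{-2y},\qquad P_2=-\tfrac13e^{-3y}\Phi',\qquad P_3=\tfrac12e^{-3y}\Phi .$$
Then $\dv\cC=-\frac12e^{-y}d\nu$. If $\nu$ is constant, $\cC$ is a Codazzi tensor.
\end{lemma}

\begin{proof}
On a surface we have, for any function $f$,
\begin{align*}
\dv(\nabla dy)^\circ&=\tfrac12d\Delta y+K\,dy, &
(\nabla dy)^\circ(\nabla y,\cdot)&=\tfrac12d|\nabla y|^2-\tfrac12\Delta y\,dy,\\
\dv(df^2)^\circ&=\Delta f\,df, &
(df^2)^\circ(\nabla y,\cdot)&=\langle\nabla f,\nabla y\rangle df-\tfrac12|\nabla f|^2dy .
\end{align*}
Adding these with $f=y$ and $f=v$ gives (\ref{divC}). Under the stated equations,
$$\tfrac12dP_1+P_1dy=\tfrac12e^{-2y}d(e^{-y}\Phi-\nu)=-P_3\,dy-\tfrac32P_2\,dv-\tfrac12e^{-2y}d\nu,$$
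which proves the second assertion.
\end{proof}

\section{One orbifold point: $\Sigma=\mathbb{CP}(1,p)$}

From now on $p\ge2$, and $\Sigma$ is the orbit space of (\ref{action}). The coordinate $z=z_2/z_1^p$ identifies $\Sigma$ with $\mathbb C\cup\{\infty\}$. The only orbifold point is $\infty$. It has order $p$, and a uniformizing coordinate there is $\zeta=z^{-1/p}$. Smoothness is always understood in the orbifold sense. We call $0$ and $\infty$ the {\em poles}.

Write $z=e^{\tau+i\psi}$. A conformal metric on $\Sigma$ has the form
$$h=e^{2s}(d\tau^2+d\psi^2)$$
away from the poles. We denote the mean of a function over $\psi$ by a bar. Then $\bar s_\tau\to1$ as $\tau\to-\infty$ and $\bar s_\tau\to-1/p$ as $\tau\to\infty$. Therefore
\begin{equation}\label{GB}
\bar s_\tau(\tau_0)=1-\frac1{2\pi}\int_{\{\tau<\tau_0\}}K\,dA,\qquad
\int_\Sigma K\,dA=2\pi\Big(1+\frac1p\Big)\le3\pi .
\end{equation}

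We call $(h,y,v)$ {\em symmetric} if $h$ and $y$ are invariant under the reflections $\psi\mapsto-\psi$ and $\psi\mapsto\pi-\psi$, while $v$ is even under the first and odd under the second. In this case the half-turn $\iota(z)=-z$ is an isometry of $h$, and $v\circ\iota=-v$. Also $v$ vanishes on the boundary of $D=\{\operatorname{Re}z>0\}$.

Fix a non-constant smooth function $\eta=\eta(\tau)$ on $\Sigma$ with $\eta_\tau\ge0$. For $0\le t\le1$ put
$$\Phi=\Phi_t(v)=1+t(\cosh3v-1).$$
We shall use that $1\le\Phi\le e^{3|v|}$, $|\Phi'|\le3\Phi$ and $0\le\Phi'/v\le9\Phi$. Consider the following system for a smooth symmetric triple $(h,y,v)$ and a real number $\mu$:
\begin{equation}\label{St}
\begin{gathered}
P_1=e^{-3y}\Phi-(1+\mu\eta)e^{-2y},\qquad P_2=-t\,e^{-3y}\sinh3v,\\
P_3=\tfrac12e^{-3y}\Phi,\qquad \bar s_\tau(0)=0 .
\end{gathered}
\end{equation}
The last condition removes the freedom to dilate $z$. The unknown $\mu$ compensates for this extra condition.

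\begin{lemma}\label{vanish}
Every solution of {\rm (\ref{St})} has $\mu=0$ and $\cC=0$. In particular, for $t=1$ it satisfies {\rm (\ref{red})}.
\end{lemma}

\begin{proof}
By Lemma \ref{codazzi}, $\dv\cC=-\frac12\mu e^{-y}d\eta$. The vector field $\partial_\tau$ is smooth and conformal on $\Sigma$, and $\cC$ is trace-free. So
$$0=\int_\Sigma(\dv\cC)(\partial_\tau)\,dA=-\frac\mu2\int_\Sigma e^{-y}\eta_\tau\,dA,$$
and $\mu=0$. Thus $\cC$ is a Codazzi tensor, and $\cC=\operatorname{Re}(T(z)dz^2)$ for an entire function $T$. Since $\cC$ is smooth in the coordinate $\zeta$, we have $T=O(|z|^{-2-2/p})$ at infinity. Hence $T=0$.
\end{proof}

In terms of $F=e^{3y/2}$, the equation $\cC=0$ reads $(\nabla dF)^\circ=-\frac94F(dv^2)^\circ$. In the coordinates $(\tau,\psi)$ this is
\begin{equation}\label{CR}
(\partial_\tau+i\partial_\psi)Z=-\tfrac94e^{-2s}F\,(v_\tau+iv_\psi)^2,\qquad Z:=e^{-2s}(F_\tau+iF_\psi).
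\end{equation}

\section{When $v\equiv0$}

Here the Killing field $\xi$ has constant length, and (\ref{St}) does not depend on $t$. We put $\delta=\sqrt p-1$.

\begin{lemma}\label{unique}
The system {\rm (\ref{St})} has exactly one solution with $v\equiv0$. It is given by
\begin{equation}\label{model}
e^{y}=\frac{R^2}{\sqrt p},\qquad e^{2s}=\frac8p\,x(1-x),\qquad R:=1+\delta x,
\end{equation}
where $x=x(\tau)\in(0,1)$ solves $x_\tau=2x(1-x)/R^2$ with $x(0)=\frac12$.
\end{lemma}

\begin{proof}
By Lemma \ref{vanish}, $\nabla F$ is a conformal vector field. It is therefore the real part of a holomorphic field $Y(z)\partial_z$, where $Y$ is entire and $Y=O(|z|^{1+1/p})$. So $Y$ is affine, and the symmetries force $\nabla F=c_1\partial_\tau$ for a real constant $c_1$. If $c_1=0$, then $y$ and $K$ are constant. This is impossible, because $\Sigma$ is a bad orbifold. So $c_1\ne0$, the functions $y$ and $s$ depend only on $\tau$, and $y$ is strictly monotone.

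Put $r=e^{y/2}$. For any functions $r,s$ of $\tau$, define
\begin{equation}\label{c12}
c_1=3e^{-2s}r^2r_\tau,\qquad c_2=\tfrac23c_1rr_\tau+r+r^{-1}.
\end{equation}
For our solution, this $c_1$ is the constant found above. The first equation of (\ref{St}) is $(r^2)_{\tau\tau}=e^{2s}(r^{-4}-r^{-2})$, or equivalently
\begin{equation}\label{ode}
(c_1)_\tau+c_1\Big(2s_\tau-\frac{r_\tau}r\Big)=\tfrac32(r^{-3}-r^{-1}).
\end{equation}
We also have the identity
\begin{equation}\label{c2}
3(c_2)_\tau=(c_1)_\tau(r^2)_\tau+c_1\big\{(r^2)_{\tau\tau}-e^{2s}(r^{-4}-r^{-2})\big\}.
\end{equation}
So $c_2$ is constant too. Let $r_0$ and $r_\infty$ be the values of $r$ at the poles. Letting $\tau\to\mp\infty$, we get
\begin{equation}\label{poles}
\begin{gathered}
2c_1=\tfrac32(r_0^{-3}-r_0^{-1}),\qquad -\tfrac2pc_1=\tfrac32(r_\infty^{-3}-r_\infty^{-1}),\\
c_2=r_0+r_0^{-1}=r_\infty+r_\infty^{-1}.
\end{gathered}
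\end{equation}
As $r_0\neq r_\infty$, the second line gives $r_0r_\infty=1$. The first line then gives $r_0^4=1/p$ and $c_1=3\delta/(4r_0)$. If we write $r=r_0(1+\delta x)$, then (\ref{c12}) becomes (\ref{model}) together with the equation for $x$. The condition $\bar s_\tau(0)=0$ means $x(0)=\frac12$.

Conversely, the equation for $x$ integrates to
$$|z|^2=\text{const}\cdot x(1-x)^{-p}e^{-\delta^2x}.$$
So $x/|z|^2$ is smooth and positive near $0$, and $(1-x)/|\zeta|^2$ is smooth and positive near $\infty$. Thus (\ref{model}) is smooth on $\Sigma$. It has $c_1$ and $c_2$ constant, so it satisfies $\cC=0$ and, by (\ref{c2}), the equation for $P_1$ with $\mu=0$. The equation for $P_3$ then follows from (\ref{divC}), since $dy\ne0$ away from the poles.
\end{proof}

We call (\ref{model}) the {\em model solution}. The corresponding horizon has two commuting Killing fields, so it is among those of \cite{KL1}.

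\begin{lemma}\label{nondeg}
For $t=0$, the linearization of {\rm (\ref{St})} at the model solution is injective on symmetric variations which preserve the conformal class.
\end{lemma}

\begin{proof}
Let $(\dot s,\dot y,\dot v,\dot\mu)$ be in the kernel, and denote all variations by dots. Since $\dv(e^y\nabla\dot v)=0$ and $\dot v$ is odd, $\dot v=0$. Differentiating the identity (\ref{divC}) at the model solution gives $\dv\dot\cC=-\frac12\dot\mu e^{-y}d\eta$, and $\dot\cC$ is trace-free. As in Lemma \ref{vanish}, $\dot\mu=0$ and $\dot\cC=0$.

It follows that the variation of the vector field $\nabla F=e^{-2s}(F_\tau\partial_\tau+F_\psi\partial_\psi)$ is conformal. So it equals $\dot c_1\partial_\tau$ for a constant $\dot c_1$. This shows first that $\dot y$, and then that $\dot s$, depends only on $\tau$.

By (\ref{c2}), $\dot c_2$ is constant. The linearization of (\ref{ode}) holds, and $\dot s_\tau$ and $\dot r_\tau$ tend to zero at the poles. Hence the linearization of (\ref{poles}) holds. As $r_0\ne r_\infty$, its second line shows that the variation of $r_0r_\infty$ is zero. Its first line then gives $\dot r_0=0$, and so $\dot c_1=\dot c_2=0$.

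Now $\dot r$ solves the linearization of the autonomous first order equation $\frac23c_1rr_\tau=c_2-r-r^{-1}$. So $\dot r=\beta r_\tau$ for a constant $\beta$, and $\dot s=\beta s_\tau$ by (\ref{c12}). The last condition of (\ref{St}) gives $\beta s_{\tau\tau}(0)=0$. Since $K>0$, we have $s_{\tau\tau}<0$, and $\beta=0$.
\end{proof}

For $t=1$, the linearization of the equation for $v$ has the quadratic form
\begin{equation}\label{Q}
Q_{h,y}(\chi)=\int_D\big(e^y|\nabla\chi|^2-3e^{-2y}\chi^2\big)\,dA_h .
\end{equation}
The following is the only place where we need an upper bound on $p$.

\begin{lemma}\label{unstable}
If $2\le p\le10$, there is $\chi\in C_c^\infty(D)$ such that $Q_{h,y}(\chi)<0$ for the model solution.
\end{lemma}

\begin{proof}
Take $\chi=\phi(x)\cos\psi$ with $\phi=x^{1/2}(1-x)^{p/2}$. This function vanishes on $\psi=\pm\pi/2$ and decays exponentially in $|\tau|$, together with its gradient. So it can be approximated in energy by functions in $C_c^\infty(D)$. By (\ref{model}),
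$$\frac{\sqrt p}{\pi}\,Q_{h,y}(\chi)=\int_0^1\Big\{x(1-x)(\phi')^2+\frac{R^4\phi^2}{4x(1-x)}-\frac{6\sqrt p\,\phi^2}{R^2}\Big\}dx .$$
The integrals of the first two terms add up to
$$I_p=\frac1{4(p+2)}+\frac1{4p}\sum_{k=0}^4\frac{4!}{(4-k)!}\,\frac{p!}{(p+k)!}\,\delta^k .$$
The measure $\phi^2dx$ has mass $\frac1{(p+1)(p+2)}$ and barycenter $\frac2{p+3}$. By Jensen's inequality, $\int_0^16\sqrt p\,\phi^2R^{-2}dx$ is at least
$$J_p=\frac{6\sqrt p}{(p+1)(p+2)}\Big(1+\frac{2\delta}{p+3}\Big)^{-2}.$$
Evaluating these expressions gives
$$\begin{array}{c|ccccccccc}
p&2&3&4&5&6&7&8&9&10\\ \hline
I_p<&.282&.229&.188&.157&.134&.116&.101&.0896&.0803\\
J_p>&.520&.335&.241&.186&.150&.124&.106&.0920&.0809
\end{array}$$
So $I_p<J_p$ in each case.
\end{proof}

\section{When $v$ is arbitrary}

In this section we bound all solutions of (\ref{St}), uniformly in $t\in[0,1]$. In a conformal coordinate in which $h$ is $e^{2s}$ times the Euclidean metric, put
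$$a=e^{2s-3y},\qquad b=e^{2s-2y},\qquad \kappa=e^{2s}K .$$
Until Proposition \ref{bound}, the operators and integrals are the Euclidean ones. By Lemma \ref{vanish},
\begin{equation}\label{flat}
\begin{gathered}
\Delta y+|\nabla y|^2=a\Phi-b,\qquad \Delta v+\langle\nabla y,\nabla v\rangle=-\tfrac13a\Phi',\\
-\Delta s=\kappa=\tfrac12a\Phi+\tfrac14|\nabla y|^2+\tfrac34|\nabla v|^2 .
\end{gathered}
\end{equation}
By (\ref{GB}) and by integration of the first equation,
\begin{equation}\label{mass}
\int_\Sigma\kappa\le3\pi,\qquad \int_\Sigma b+\int_\Sigma|\nabla y|^2=\int_\Sigma a\Phi\le6\pi .
\end{equation}

\begin{lemma}\label{local}
Let $(s,y,v)$ be a smooth solution of {\rm (\ref{flat})} on the closed unit disc $B$, with $\int_B\kappa\le\frac32\pi$ and $\int_B(b+v^2)\le\Lambda$. Then, on the concentric disc of radius $\frac12$, the functions $a$ and $b$ are bounded, and $v,\nabla v,\nabla y$ are bounded in $C^{1/3}$, by a constant depending only on $\Lambda$.
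\end{lemma}

\begin{proof}
Let $y_B$ be the mean of $y$ on $B$. The functions $y-y_B$ and $v$ are bounded in $H^1(B)$. By Trudinger's inequality, $e^{|y-y_B|}$ and $e^{|v|}$ are bounded in every $L^q(B)$, $q<\infty$.

Write $s=s_1+s_2$, where $s_2$ is harmonic and $s_1=0$ on $\partial B$. Then $s_1\ge0$. The inequality of Brezis and Merle \cite[Theorem 1]{BM} states that
$$\int_B\exp\Big(\frac{(4\pi-\epsilon)s_1}{\|\kappa\|_{L^1}}\Big)\le\frac{16\pi^2}\epsilon\qquad(0<\epsilon<4\pi).$$
With $\epsilon=\pi/4$, it bounds $e^{2s_1}$ in $L^{5/4}(B)$.

From now on we shrink the disc slightly at each step. We have $e^{2s_2-3y}\le a$ and $e^{2s_2-2y}\le b$, and $a,b$ are bounded in $L^1$. By Jensen's inequality and the mean value property, $2s_2-3y_B$ and $2s_2-2y_B$ are bounded above. Put $\rho=e^{y-y_B}$. By H\"older's inequality, $a\Phi$, $b$ and their products with $\rho$ are bounded in $L^{6/5}$.

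As $\Delta\rho=\rho(a\Phi-b)$, the function $\rho$ is bounded in $W^{2,6/5}\subset W^{1,3}\subset C^{1/3}$. Since $\rho^{-1}$ is bounded in $L^7$, this H\"older bound gives a positive lower bound for $\rho$. Thus $\nabla y$ is bounded in $L^3$, and $\langle\nabla y,\nabla v\rangle$ in $L^{6/5}$. So $v$ is bounded in $W^{2,6/5}$, and $\nabla v$ in $L^3$.

It follows that $\kappa$ is bounded in $L^{6/5}$. Hence $s_1$ is bounded, and so are $a$ and $b$. Two more applications of the $L^q$ estimates, with $q=\frac32$ and $q=3$, bound $y-y_B$ and $v$ in $W^{2,3}\subset C^{1,1/3}$.
\end{proof}

We apply this on the cylinder with coordinates $(\tau,\psi)$. A unit disc there is disjoint from its image under $\iota$, and $\kappa$ is $\iota$-invariant. So the disc carries at most $\frac32\pi$ of curvature. Also $\bar v=0$, so that $\int v^2\le\int v_\psi^2$ is bounded. Thus Lemma \ref{local} applies to every unit disc.

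The function $s-\bar s$ is bounded on the cylinder. Hence
\begin{equation}\label{green}
\nabla(s-\bar s)=\nabla G*\kappa,
\end{equation}
where $G$ is the Green function of the cylinder for functions with zero mean in $\psi$. Its gradient is integrable and decays exponentially. Together with (\ref{GB}), this bounds $\nabla s$. We conclude that
\begin{equation}\label{unif}
\nabla s,\ \nabla y,\ v,\ \nabla v,\ a,\ b,\ \kappa\ \text{ are uniformly bounded in $C^{1/3}$ on the cylinder.}
\end{equation}

Next we consider the poles. As $\kappa>0$, there are unique numbers $\tau_-<0<\tau_+$ with
$$\bar s_\tau(\tau_-)=\frac12,\qquad \bar s_\tau(\tau_+)=-\frac1{2p}.$$
We call $e^{-\tau_-}z$ and $e^{\tau_+/p}\zeta$ the {\em adapted coordinates} at the poles. By (\ref{GB}), the unit disc in either adapted coordinate carries curvature exactly $\pi$. The function $v$ has zero mean on it. So Lemma \ref{local} applies to these discs too. Combining this with (\ref{unif}), we see that on each compact set of an adapted coordinate plane, $a$ and $b$ are bounded, $v$ is bounded in $C^{1,1/3}$, and $y$ and $s$ are bounded in $C^{1,1/3}$ up to additive constants.

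It remains to show that the two poles cannot move apart.

\begin{lemma}\label{neck}
The number $\ell=\tau_+-\tau_-$ is bounded by a constant depending only on $p$.
\end{lemma}

\begin{proof}
Suppose that $\ell\to\infty$ along a sequence of solutions. We pass to subsequences freely and assume that $t$ converges.

{\em Step 1: the limit at a pole.} Fix a pole, and let $n\in\{1,p\}$ be its order. Replace $(\tau,\psi)$ by $(\tau-\tau_-,\psi)$ or by $(\tau_+-\tau,-\psi)$, so that this pole lies at $\tau=-\infty$. Subtract constants from $s$ and $y$ so that $\bar s(0)=\bar y(0)=0$. Then $a=Ae^{2s-3y}$ and $b=Be^{2s-2y}$, with bounded constants $A$ and $B$. The solutions converge in $C^1_{loc}$ on the adapted coordinate plane to a solution of (\ref{flat}), with limiting constants $A,B\ge0$.

These two constants are not both zero. Otherwise $e^y$ would be a positive harmonic function on the plane, hence constant. Then $v$ would be harmonic with finite energy, hence constant, and $\kappa$ would vanish. But the unit disc carries curvature $\pi$.

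By (\ref{mass}) and Jensen's inequality, the limit therefore satisfies
\begin{equation}\label{finite}
\int_0^\infty e^{2\bar s-k\bar y}\,d\tau<\infty\qquad\text{for $k=2$ or $k=3$.}
\end{equation}
The finiteness of $\int|\nabla y|^2$ gives $|\bar y|\le C\sqrt\tau$. As $\bar s$ is concave, (\ref{finite}) implies $\lim_{\tau\to\infty}\bar s_\tau\le0$. Since $\bar s_\tau(-\infty)=1/n$, the limit carries curvature at least $2\pi/n$ on the cylinder.

This holds at both poles, while the total curvature is $2\pi+2\pi/p$. So equality holds at both poles. In particular, in each limit $\bar s_\tau$ decreases to $0$, and hence
\begin{equation}\label{sbar}
\bar s\ge0\quad\text{for }\tau\ge0 .
\end{equation}

{\em Step 2: decay of $v$.} By Step 1, the curvature carried by the neck $L\le\tau\le\ell-L$ is as small as we like if $L$ is large and we go far enough in the sequence. By (\ref{unif}), $\kappa$ is then uniformly small there. Using (\ref{flat}), (\ref{GB}) and (\ref{green}), for any $\epsilon>0$ we can fix $L$ so that eventually
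\begin{equation}\label{small}
a\Phi+|\nabla y|+|\nabla s|\le\epsilon\qquad\text{for }L\le\tau\le\ell-L .
\end{equation}

The function $v$ vanishes on $\psi=\pm\pi/2$, and it solves
$$\mathcal Lv:=\Delta v+\langle\nabla y,\nabla v\rangle+qv=0,\qquad 0\le q:=\frac{a\Phi'}{3v}\le3\epsilon$$
on the neck. On the part $|\psi|\le\pi/2$ of the neck, the function
$$\beta=\big(e^{-\tau/2}+e^{-(\ell-\tau)/2}\big)\cos\tfrac34\psi$$
is positive and satisfies $\Delta\beta=-\frac5{16}\beta$ and $|\nabla\beta|\le3\beta$. We take $\epsilon=\frac1{20}$. Then $\mathcal L\beta<0$, and the maximum principle gives $|v|\le C\beta$. Here and below $C$ may depend on $L$, but not on the term of the sequence. By the symmetry of $v$, interior gradient estimates and (\ref{unif}),
\begin{equation}\label{decay}
|\nabla v|\le Ce^{-\tau/2}\qquad\text{for }0\le\tau\le\ell/2 .
\end{equation}

{\em Step 3: use of the equation $\cC=0$.} Expand the function $Z$ of (\ref{CR}) as $Z=\sum_kZ_k(\tau)e^{ik\psi}$. By symmetry $Z_0$ is real. Passing from one pole to the other reverses the sign of $Z$, up to a positive factor. So we may choose the pole so that $Z_0(\ell/2)\le0$ along the sequence.

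By (\ref{unif}) and (\ref{small}), on $0\le\tau\le\ell/2$ we have
\begin{equation}\label{growth}
e^{2s}+e^{-2s}F+|Z|\le Ce^{\tau/4}.
\end{equation}
So by (\ref{decay}) the right hand side of (\ref{CR}), which we write as $\sum_k g_ke^{ik\psi}$, is bounded by $Ce^{-3\tau/4}$. The equation (\ref{CR}) says that $Z_k'-kZ_k=g_k$. Integrating the equation for $k=0$ from $\tau$ to $\ell/2$, we obtain
\begin{equation}\label{Z0}
Z_0(\tau)\le Ce^{-3\tau/4}.
\end{equation}

Now pass to the limit at the chosen pole. All these estimates then hold for every $\tau\ge0$. By (\ref{growth}), $Z_k$ does not contain the growing solution $e^{k\tau}$ when $k\ge1$. Thus
$$Z_k(\tau)=\begin{cases}
-\int_\tau^\infty e^{k(\tau-\tau')}g_k(\tau')\,d\tau', & k\ge1,\\[3pt]
e^{k\tau}Z_k(0)+\int_0^\tau e^{k(\tau-\tau')}g_k(\tau')\,d\tau', & k\le-1 .
\end{cases}$$
By Minkowski's inequality, $\|Z-Z_0\|_{L^2(d\psi)}\le Ce^{-3\tau/4}$. Together with (\ref{growth}) and (\ref{Z0}), this gives
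$$\bar F_\tau=\frac1{2\pi}\int_0^{2\pi}e^{2s}\operatorname{Re}Z\,d\psi\le Ce^{-\tau/2}.$$
So $\bar F$ is bounded above for $\tau\geq0$, and by Jensen's inequality so is $\bar y$. In view of (\ref{sbar}), this contradicts (\ref{finite}).
\end{proof}

Fix a smooth rotationally symmetric conformal metric $h_0$ on $\Sigma$, and write $h=e^{2\sigma}h_0$.

\begin{prop}\label{bound}
For every solution of {\rm (\ref{St})} with $t\in[0,1]$, the functions $\sigma$, $y$ and $v$ are bounded in $C^1(\Sigma,h_0)$ by a constant depending only on $p$ and $h_0$.
\end{prop}

\begin{proof}
By Lemma \ref{neck}, $\tau_\pm$ are bounded, since $\tau_-<0<\tau_+$. So the estimates preceding that lemma bound $v$, $y-y_*$ and $\sigma-\sigma_*$ in $C^1(\Sigma,h_0)$, where $y_*$ and $\sigma_*$ are the means with respect to $h_0$.

Integrating $\Delta_he^y=e^{-2y}\Phi-e^{-y}$, we get $\int e^{-2y}\Phi\,dA_h=\int e^{-y}dA_h$. This bounds $y_*$. Then (\ref{mass}) bounds $\sigma_*$ from above.

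By (\ref{mass}), $\int|\nabla y|^2dA_h\le Ce^{2\sigma_*}$. Multiplying the equation for $v$ by $e^yv$ and integrating gives $\int|\nabla v|^2dA_h\le Ce^{2\sigma_*}$. Hence $2\pi\le\int K\,dA_h\le Ce^{2\sigma_*}$, which bounds $\sigma_*$ from below.
\end{proof}

\section{Near-horizon geometries and proofs of theorems}

\subsection{A solution with $v\not\equiv0$}

We use the existence, homotopy and excision properties of the Leray--Schauder degree, and the fact that a nondegenerate zero has index $\pm1$; see \cite[Section 8]{De}.

\begin{prop}\label{exist}
If $2\le p\le10$, then {\rm (\ref{St})} with $t=1$ has a solution with $v\not\equiv0$.
\end{prop}

\begin{proof}
Let $\mathcal B$ be the Banach space of quadruples $(\sigma,y,v,\mu)\in C^1(\Sigma)^3\times\mathbb R$ such that $(e^{2\sigma}h_0,y,v)$ is symmetric. Let $\varepsilon$ be the sign of $\operatorname{Re}z$. Fix a smooth function $\chi_0\not\equiv0$ which has the symmetries of $v$ and is nonnegative on $D$. For $t,\gamma\in[0,1]$ put
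\begin{align*}
N_1&=-K_{h_0}+\tfrac12e^{2\sigma-3y}\Phi_t(v)+\tfrac14|\nabla y|^2+\tfrac34|\nabla v|^2,\\
N_2&=|\nabla y|^2-e^{2\sigma-3y}\Phi_t(v)+(1+\mu\eta)e^{2\sigma-2y},\\
N_3&=\langle\nabla y,\nabla v\rangle+t\,e^{2\sigma-3y}\,\varepsilon\sinh3|v|+\gamma\chi_0 ,
\end{align*}
where all operators now refer to $h_0$. These are continuous functions, because $v=0$ on $\partial D$. With $\mathcal G=(1-\Delta)^{-1}$, define
$$\cK_{t,\gamma}(\sigma,y,v,\mu)=\big(\mathcal G(\sigma+N_1),\ \mathcal G(y+N_2),\ \mathcal G(v+N_3),\ \mu+\bar s_\tau(0)\big).$$
This is a continuous family of compact maps of $\mathcal B$.

At a fixed point,
\begin{equation}\label{super}
-\dv(e^y\nabla v)=t\,e^{2\sigma-2y}\sinh3|v|+\gamma e^y\chi_0\ge0\quad\text{on }D .
\end{equation}
So $v\ge0$ on $D$, and $\varepsilon\sinh3|v|=\sinh3v$ on $\Sigma$. By elliptic regularity, the fixed points of $\cK_{t,0}$ are smooth solutions of (\ref{St}). By Lemma \ref{vanish} and Proposition \ref{bound}, they all lie in one open ball $\mathcal U\subset\mathcal B$. Hence $\deg(I-\cK_{t,0},\mathcal U,0)$ does not depend on $t$.

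When $t=\gamma=0$, (\ref{super}) gives $v\equiv0$. By Lemma \ref{unique}, the model solution is the only fixed point. The map $\cK_{0,0}$ is smooth, and by Lemma \ref{nondeg} this fixed point is nondegenerate. So
\begin{equation}\label{deg}
\deg(I-\cK_{1,0},\mathcal U,0)=\pm1 .
\end{equation}

Now take $t=1$, and let $\chi$ be as in Lemma \ref{unstable}. Choose a small ball $\mathcal V\subset\mathcal U$ about the model solution such that $Q_{h,y}(\chi)<0$ on its closure. Consider a fixed point of $\cK_{1,\gamma}$ in that closure. If $v\not\equiv0$, then $v>0$ on $D$ by the strong maximum principle, and (\ref{super}) gives $-\dv(e^y\nabla v)\ge3e^{2\sigma-2y}v$. Multiplying by $\chi^2/v$ and integrating, we obtain
$$Q_{h,y}(\chi)\ge\int_De^y\Big|\nabla\chi-\frac\chi v\nabla v\Big|^2dA_{h_0}\ge0,$$
a contradiction. So $v\equiv0$. Then $\gamma=0$ by (\ref{super}), and the fixed point is the model solution.

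Thus no $\cK_{1,\gamma}$ has a fixed point on $\partial\mathcal V$, and $\cK_{1,1}$ has none in $\mathcal V$. It follows that $\deg(I-\cK_{1,0},\mathcal V,0)=0$. By (\ref{deg}), $\cK_{1,0}$ has a fixed point outside $\mathcal V$. By Lemma \ref{unique}, it has $v\not\equiv0$.
\end{proof}

\subsection{The horizons and their Killing fields}\label{build}

Let $(h,y,v)$ be given by Proposition \ref{exist}. Let $\xi_0$ be the generator of (\ref{action}), and orient $\Sigma$ so that the curvature forms of connections on $\mathbb S^3\to\Sigma$ have positive integral, which is then $2\pi/p$. Choose $c>0$ with
$$c\int_\Sigma e^{-2y-3v}dA_h=\frac{2\pi}p .$$
A $2$-form on $\Sigma$ with zero integral is exact. So there is a connection form $\vartheta_0$ on $\mathbb S^3$ with $\vartheta_0(\xi_0)=1$ and $d\vartheta_0=c\,e^{-2y-3v}dA_h$.

Put $\xi=c\,\xi_0$ and $\vartheta=\vartheta_0/c$, and define $g$, $w$ and $X$ by (\ref{gdef}) and (\ref{Xdef}). They are smooth on $\mathbb S^3$, since $h,y,v$ are smooth in the orbifold sense. By Lemmas \ref{vanish} and \ref{reduce}, $(\mathbb S^3,g,X)$ satisfies (\ref{hor}).

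\begin{lemma}\label{killing}
Every Killing field $V$ of $g$ is a constant multiple of $\xi$.
\end{lemma}

\begin{proof}
We first show that $V$ preserves $X$. Put $Y=[V,X]$. The Lie derivative of (\ref{hor}) along $V$ is
$$\mathcal L_Yg=X^\flat\otimes Y^\flat+Y^\flat\otimes X^\flat .$$
Along a geodesic $\alpha$, this gives $\langle Y,\alpha'\rangle'=\langle X,\alpha'\rangle\langle Y,\alpha'\rangle$. By (\ref{Xdef}), the bounded function $f=w^2\langle Y,\alpha'\rangle$ satisfies
$$f'=w^{-2}\langle\xi,\alpha'\rangle f .$$
The number $\langle\xi,\alpha'\rangle$ is constant along $\alpha$. If it is not zero, then $f$ grows exponentially in one direction unless $f\equiv0$. So $Y$ is orthogonal to every vector which is not orthogonal to $\xi$. As $\xi$ has no zeros, $Y=0$.

The function $\Gamma=w^2$ solves $\dv(\nabla\Gamma+\Gamma X)=\dv\xi=0$. If $f\Gamma$ is another solution, then $\dv(\Gamma\nabla f)+\xi f=0$, and $f$ is constant by the maximum principle. Since $V\Gamma$ is a solution with zero integral, $V\Gamma=0$. Therefore the flow of $V$ preserves $w$ and $\xi$. It descends to a flow on $\Sigma$ which preserves $h$ and $v$.

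Suppose that this flow is nontrivial. The orientation preserving isometries of $(\Sigma,h)$ fix the orbifold point, so they form a compact group of complex affine maps of $\mathbb C$. Such a group has a common fixed point. This point is $0$, because the group contains $\iota$. So the flow consists of all rotations about $0$, and it contains $\iota$. Then $v=v\circ\iota=-v$, contrary to $v\not\equiv0$.

Hence $V=f\xi$ for a function $f$. The Killing equation gives $df\otimes\xi^\flat+\xi^\flat\otimes df=0$, so $f$ is constant.
\end{proof}

\subsection{Proofs of Theorems}

\begin{proof}[Proof of Theorem \ref{main1}]
The horizon was constructed in Subsection \ref{build}, and its Killing fields are determined by Lemma \ref{killing}. The identity component of its isometry group is the circle (\ref{action}). This circle has exactly one exceptional orbit, with isotropy group of order $p$. So the homothety class of $g$ determines $p$.
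\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
When $n$ is prime to $p$, the subgroup $\mathbb Z_n$ of the circle (\ref{action}) acts freely on $\mathbb S^3$ with quotient $L(n,p)$. It preserves $g$, $X$ and $\xi$. So the quotient is a horizon, and (\ref{nhg}) is the required Ricci flat spacetime. Killing fields of the quotient lift to $\mathbb S^3$, so they are multiples of $\xi$ by Lemma \ref{killing}. On the other hand, every cross-section classified in \cite{KL1,HI} has two independent commuting Killing fields.
\end{proof}

\end{document}
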